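\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\gldim}{\operatorname{gl\,dim}}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{hypothesis}[equation]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}

\begin{document}

\title{Simple noetherian algebras of finite global dimension}
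\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Bbbk$ be an infinite field and $R$ a simple noetherian $\Bbbk$-algebra of finite global dimension. We prove that $R$ is Morita equivalent to a domain. This settles a question from the 1970s for all simple rings with infinite center, and in particular in characteristic zero. The proof lowers the projective dimension of a uniform right ideal by passing to the kernel of a surjection onto a torsion module. We also show that finitely generated projective $R$-modules are direct sums of uniform modules, and we determine when $R$ is a matrix ring over a domain.
\end{abstract}

\maketitle

\section{Introduction}

We fix an infinite field $\kk$ of arbitrary characteristic. Unless we say otherwise, rings are unital $\kk$-algebras and modules are right modules. A noetherian ring is noetherian on both sides.

A simple artinian ring is a matrix ring over a division ring, and by Goldie's theorem every simple noetherian ring $R$ is an order in such a ring. One may hope that $R$ is itself a matrix ring over a domain, or at least Morita equivalent to a domain. These questions go back to Faith and are a main theme of the book \cite{CF}. Both have negative answers. Zalesskii and Neroslavskii \cite{ZN} found a simple noetherian ring which has zero divisors but no nontrivial idempotents, and Stafford \cite{StEx} proved that it is not Morita equivalent to a domain.

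That ring has infinite global dimension. The problem which remained is whether a simple noetherian ring of \emph{finite} global dimension must be Morita equivalent to a domain. The best general results that we know of are the following.

\begin{theorem*}[Faith and Michler, see {\cite{CF}}; Stafford, {\cite{StMor}}]
Let $R$ be a simple noetherian ring of finite global dimension. If $\gldim R\leq 2$, or if $R$ has Krull dimension one, then $R$ is Morita equivalent to a domain.
\end{theorem*}

We remove both restrictions on the dimension, for algebras over an infinite field.

\begin{theorem*}[Theorem~\ref{thm.main} and Corollary~\ref{cor.uniform}]
Let $R$ be a simple noetherian $\kk$-algebra of finite global dimension. Then $R$ is Morita equivalent to a domain, and every finitely generated projective $R$-module is a direct sum of uniform modules. In particular, if $0$ and $1$ are the only idempotents of $R$, then $R$ is a domain.
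\end{theorem*}

We do not assume that $R$ is finitely generated, that it has a filtration, or that its Krull dimension is finite. The center of a simple ring is a field, so the theorem covers every simple noetherian ring of finite global dimension whose center is infinite. We do not settle the case of a finite center $F$. There we obtain the conclusion only after extending scalars to $F(s)$ (Corollary~\ref{cor.finite}).

A related construction appears in the work of Ferraro, Gaddis, and Won \cite{FGW} on simple $\ZZ$-graded domains of Gelfand--Kirillov dimension two. Their basic operation replaces a rank one module by the kernel of a surjection onto a torsion module whose projective dimension is under control. In this way they produce the rank one graded projective modules over a simple generalized Weyl algebra \cite[\S 4.2]{FGW}, and then the involutions from which their commutative ring is built \cite[\S 4.4]{FGW}. Their translation principle compares an algebra with the endomorphism ring of such a modified right ideal \cite[\S 3]{FGW}. We use a similar operation on a module which is not yet projective, and choose the torsion quotient so that the projective dimension drops. This is carried out in Section~\ref{sec.translation}.

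In \cite{FGW} the necessary surjections can be read off from structure constants. Without a grading their existence is the main difficulty, and Section~\ref{sec.surj} is devoted to it. We place a given homomorphism in a family with many central parameters. Simplicity lets us choose the family so that its cokernel has arbitrarily large grade. Grade does not drop under general specialization, and a module whose grade exceeds the global dimension is zero. Several ingredients have older sources. The use of general sections comes from commutative algebra \cite{Serre,EE}. The way we exploit faithfulness is modeled on Stafford's work on generators \cite{StFaith}. The comparison of the grade of a module with that of its associated graded module is standard \cite{Bjork}.

In Section~\ref{sec.proj} we apply the surjection theorem to projective modules. Stafford proved splitting and cancellation theorems for simple noetherian rings in a range that depends on the Krull dimension \cite{StStable}. Bounds independent of the dimension were found for Weyl algebras by Stafford \cite{StWeyl}, and for differential operators on smooth affine varieties by Coutinho and Holland \cite{CH}. We show that, for $R$ as in our theorem, splitting occurs whenever the ranks allow it, and cancellation holds from rank two onwards. Finite global dimension does not force $R$ to be a matrix ring over a domain (see \cite{Goodearl} and Example~\ref{ex.alt}). We identify the only obstruction: if $R$ has uniform dimension $n$, then it is such a matrix ring exactly when $[R]$ is divisible by $n$ in $K_0(R)$ (Corollary~\ref{cor.matrix}).

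\section{Preliminaries}
\label{sec.prelim}

This section collects the facts about torsion, grade, and Morita equivalence that we need. Our general references are \cite{GW} and \cite{MR}.

\subsection{Rank and torsion}

Let $R$ be a simple noetherian ring and $Q$ its simple artinian quotient ring. The \emph{rank} $\rk M$ of a finitely generated $R$-module $M$ is the length of the $Q$-module $M\otimes_R Q$. Rank is additive on short exact sequences, and $M$ is torsion exactly when $\rk M=0$. For a torsion-free module the rank is the uniform dimension. Note that $\rk R>1$ unless $R$ is a domain. We use the following standard facts \cite[Chapter 7]{GW}.

\begin{enumerate}
\item[(F1)] The annihilator of an element of a torsion module is an essential right ideal.
\item[(F2)] A submodule $L$ of a torsion-free module $K$ is essential if and only if $K/L$ is torsion. In that case a nonzero homomorphism from $K$ to a torsion-free module is nonzero on $L$.
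\item[(F3)] A finitely generated torsion-free module embeds in a free module. Hence every finitely generated module of positive rank has a nonzero homomorphism to $R$.
\item[(F4)] If $M$ is a nonzero module and $J$ is a nonzero right ideal, then $MJ\neq0$.
\end{enumerate}

Only (F4) uses simplicity. Given a homomorphism $\lambda\colon K\to R$ and an element $b$ of a module $M$, we write $b\lambda\colon K\to M$ for the homomorphism $x\mapsto b\lambda(x)$.

\subsection{Grade}

Let $S$ be a noetherian ring and $N$ a finitely generated $S$-module. The \emph{grade} of $N$ is
\[
j_S(N)=\inf\{i \mid \Ext^i_S(N,S)\neq0\},
\]
with $\inf\emptyset=\infty$. Each $\Ext^i_S(N,S)$ is a finitely generated left $S$-module. If $N$ has a finite filtration whose factors have grade at least $c$, then $j_S(N)\geq c$.

Suppose that $x$ is a central element of $S$ which acts injectively on both $S$ and $N$, and put $\overline S=S/xS$. A free resolution of $N$ reduces modulo $x$ to a free resolution of $N/Nx$ over $\overline S$. Dualizing gives a long exact sequence
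\begin{equation}\label{eq.les}
\cdots\to\Ext^i_S(N,S)\xrightarrow{x}\Ext^i_S(N,S)\to\Ext^i_{\overline S}(N/Nx,\overline S)\to\Ext^{i+1}_S(N,S)\xrightarrow{x}\cdots .
\end{equation}

\begin{lemma}\label{lem.grade}
Let $S$ be a noetherian ring and $c\geq1$.
\begin{enumerate}
\item Let $N$ be a finitely generated module over $T=S[t_1,\dots,t_m]$ which is annihilated by $c$ distinct variables. Then $j_T(N)\geq c$.
\item Suppose that $S$ is graded by the nonnegative integers, and grade $S[h]$ by setting $\deg h=1$. Let $N$ be a finitely generated graded $S[h]$-module on which $h$ acts injectively. If $j_S(N/Nh)\geq c$, then $j_{S[h]}(N)\geq c$.
\item Let $N$ be a finitely generated $S[t]$-module with $j_{S[t]}(N)\geq c$. Then $j_S(N/N(t-a))\geq c$ for all but finitely many $a\in\kk$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may assume that $t_1,\dots,t_c$ annihilate $N$. Put $T_l=T/(t_1,\dots,t_l)$. For $l<c$ there is an exact sequence
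\[
0\to T_l\xrightarrow{t_{l+1}}T_l\to T_{l+1}\to0,
\]
and $t_{l+1}$ acts as zero on $\Ext^i_T(N,T_l)$. Thus $\Hom_T(N,T_l)=0$, and for $i\geq1$ the group $\Ext^i_T(N,T_l)$ is a quotient of $\Ext^{i-1}_T(N,T_{l+1})$. Descending induction on $l$ shows that $\Ext^i_T(N,T_l)=0$ for $i<c-l$. Now take $l=0$.

(2) Let $i<c$. By \eqref{eq.les}, $h$ acts surjectively on $\Ext^i_{S[h]}(N,S[h])$. This left module is graded and finitely generated, so its degrees are bounded below. Since $h$ has positive degree, the module is zero.

(3) Let $Y$ be a noetherian left or right $S[t]$-module. The kernels of the elements $t-a$ on $Y$, for $a\in\kk$, are submodules whose sum is direct. So only finitely many of them are nonzero. Apply this to $N$ and to $\Ext^c_{S[t]}(N,S[t])$. For all but finitely many $a$, the element $t-a$ acts injectively on both. For these $a$, the sequence \eqref{eq.les} gives $\Ext^i_S(N/N(t-a),S)=0$ for all $i<c$.
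\end{proof}

\subsection{Simple rings and Morita equivalence}

The following criterion is well known; see \cite{CF}.

\begin{lemma}\label{lem.criterion}
A simple noetherian ring $R$ is Morita equivalent to a domain if and only if it has a finitely generated uniform projective module $U$. In that case $\End_R(U)$ is such a domain.
\end{lemma}

\begin{proof}
Given $U$, its trace ideal is nonzero and hence equal to $R$. So $U$ is a progenerator. By (F2), every nonzero endomorphism of $U$ is injective, and therefore $\End_R(U)$ is a domain. Conversely, a domain $D$ which is Morita equivalent to $R$ is noetherian, so $D_D$ is uniform. The equivalence takes $D_D$ to the required module.
\end{proof}

Most of our arguments need less than finite global dimension.

\begin{hypothesis}\label{hyp}
The ring $R$ is a simple noetherian $\kk$-algebra. There is an integer $d\geq 0$ such that every finitely generated left $R$-module of finite projective dimension has projective dimension at most $d$.
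\end{hypothesis}

The second condition holds if $\gldim R\leq d$, and more generally if ${}_RR$ has injective dimension at most $d$. We use it only through the next lemma, whose argument goes back to Bass \cite{BassFin}.

\begin{lemma}\label{lem.vanish}
Assume Hypothesis~\ref{hyp}. If $N$ is a finitely generated $R$-module with $j_R(N)>d$, then $N=0$.
\end{lemma}

\begin{proof}
Let $P_\bullet\to N$ be a resolution by finitely generated projective modules, and write $P_i^*=\Hom_R(P_i,R)$. Since $j_R(N)>d$, there is an exact sequence of left modules
\[
0\to P_0^*\to P_1^*\to\cdots\to P_{d+1}^*\to X\to0 .
\]
The projective dimension of $X$ is finite, hence at most $d$. Dualizing again, we find that $N=\coker(P_1\to P_0)\cong\Ext^{d+1}_R(X,R)=0$.
\end{proof}

\section{Surjections onto torsion modules}
\label{sec.surj}

In this section $R$ is a simple noetherian $\kk$-algebra. Our aim is to show that a homomorphism to a torsion module becomes surjective after adding a homomorphism which factors through $R$. We first choose the directions in which to perturb it.

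\begin{lemma}\label{lem.blocks}
Let $M$ be a nonzero finitely generated torsion module, $J$ a nonzero right ideal, and $c\geq1$. There exist a chain of submodules
\[
0=M_0\subsetneq M_1\subsetneq\cdots\subsetneq M_\ell=M
\]
and elements $b_1,\dots,b_{\ell c}$ of $M$ with the following property. Put
\[
J_i=\{r\in J\mid b_1r=\cdots=b_{i-1}r=0\}\quad\text{and}\quad B_i=b_iJ_i .
\]
Then $M_j\subseteq M_{j-1}+B_i$ whenever $1\leq j\leq\ell$ and $(j-1)c<i\leq jc$.
\end{lemma}

\begin{proof}
However the $b_i$ are chosen, every $J_i$ is nonzero by (F1). Suppose that $M_{j-1}\neq M$ and $b_1,\dots,b_{(j-1)c}$ have been constructed. For $i=(j-1)c+1$, apply (F4) to $M/M_{j-1}$ and $J_i$. This gives $b_i\in M$ with $B_i\not\subseteq M_{j-1}$.

Now suppose that $(j-1)c<i<jc$ and $B_i\not\subseteq M_{j-1}$. Apply (F4) to the nonzero module $(B_i+M_{j-1})/M_{j-1}$ and to $J_{i+1}$. This gives $b_{i+1}\in B_i$ with $B_{i+1}\not\subseteq M_{j-1}$. Since $b_{i+1}\in B_i$, we also have $B_{i+1}\subseteq B_i$.

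We have obtained a descending chain $B_{(j-1)c+1}\supseteq\cdots\supseteq B_{jc}$, none of whose terms lies in $M_{j-1}$. Set $M_j=M_{j-1}+B_{jc}$. This module strictly contains $M_{j-1}$ and satisfies the required inclusions. Since $M$ is noetherian, the construction reaches $M$ after finitely many steps.
\end{proof}

The next result needs no homological assumption on $R$.

\begin{proposition}\label{prop.grade}
Let $K$ be a finitely generated module and $M$ a finitely generated torsion module. Let $f\colon K\to M$ and $\lambda\colon K\to R$ be homomorphisms with $\lambda\neq0$. For every $c\geq1$ there exists $b\in M$ such that
\[
j_R\big(\coker(f+b\lambda)\big)\geq c .
\]
\end{proposition}

\begin{proof}
We may assume that $M\neq0$. Apply Lemma~\ref{lem.blocks} with $J=\lambda(K)$, retain its notation, and put $m=\ell c$. Let
\[
T=R[t_1,\dots,t_m]
\]
and grade $T[h]$ by $\deg R=0$, $\deg t_i=m+1-i$, and $\deg h=1$. Write $M[t]=M\otimes_RT$ and $M[t,h]=M\otimes_RT[h]$, with $M$ in degree zero, and similarly for other modules. Define a $T[h]$-linear map $\Phi\colon K[t,h]\to M[t,h]$ by
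\[
\Phi(x)=f(x)h^m+\sum_{i=1}^m b_i\lambda(x)\,t_ih^{i-1}\qquad(x\in K).
\]
For $x\in K$ the element $\Phi(x)$ is homogeneous of degree $m$. Hence
\[
W=\{w\in M[t,h]\mid wh^e\in\im\Phi\text{ for some }e\geq0\}
\]
is a graded submodule. The quotient $N=M[t,h]/W$ is a finitely generated graded $T[h]$-module on which $h$ acts injectively.

We first show that $j_T(N/Nh)\geq c$. Let $r\in J_i$ and choose $x\in K$ with $\lambda(x)=r$. Since $b_1r=\cdots=b_{i-1}r=0$, we have
\[
\Phi(x)=\Big(b_ir\,t_i+\sum_{l>i}b_lr\,t_lh^{l-i}+f(x)h^{m+1-i}\Big)h^{i-1}.
\]
The element in parentheses lies in $W$ and is congruent to $b_ir\,t_i$ modulo $h$. Therefore the natural surjection $M[t]\to N/Nh$ kills $B_it_i$ for every $i$. Let $Y_j$ be the image of $M_j[t]$ in $N/Nh$. If $(j-1)c<i\leq jc$, then
\[
M_jt_i\subseteq M_{j-1}t_i+B_it_i,
\]
so that $Y_jt_i\subseteq Y_{j-1}$. Thus $0=Y_0\subseteq\cdots\subseteq Y_\ell=N/Nh$ is a filtration in which each factor is annihilated by $c$ distinct variables. By Lemma~\ref{lem.grade}(1), $j_T(N/Nh)\geq c$.

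Lemma~\ref{lem.grade}(2) now gives $j_{T[h]}(N)\geq c$. Apply Lemma~\ref{lem.grade}(3) to the variables $h,t_1,\dots,t_m$ in turn. Since $\kk$ is infinite, we obtain $a_0,a_1,\dots,a_m\in\kk$ with $a_0\neq0$ such that the $R$-module
\[
N_a=N/N(h-a_0,\,t_1-a_1,\,\dots,\,t_m-a_m)
\]
has grade at least $c$.

It remains to identify $N_a$. It is the quotient of $M$ by the image of $W$ under evaluation at $h=a_0$ and $t_i=a_i$. Because $a_0\neq0$, the modules $W$ and $\im\Phi$ have the same image. Evaluating $\Phi$ gives $a_0^m(f+b\lambda)$, where
\[
b=\sum_{i=1}^m a_ia_0^{\,i-1-m}\,b_i .
\]
Hence $N_a=\coker(f+b\lambda)$.
\end{proof}

\begin{theorem}\label{thm.surj}
Assume Hypothesis~\ref{hyp}. Let $K$ be a finitely generated module and $M$ a finitely generated torsion module. Let $f\colon K\to M$ and $\lambda\colon K\to R$ be homomorphisms with $\lambda\neq0$. Then $f+b\lambda$ is surjective for some $b\in M$.
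\end{theorem}

\begin{proof}
Take $c=d+1$ in Proposition~\ref{prop.grade} and apply Lemma~\ref{lem.vanish}.
\end{proof}

\begin{remark}
The case $K=R$, $\lambda=\mathrm{id}$, $f=0$ says that $M$ is cyclic. For torsion modules of finite length this is classical and holds over every simple noetherian ring; see \cite{StFaith}. For us the freedom to prescribe $f$ is essential, because $f$ and $f+b\lambda$ induce the same maps on $\Ext^i(-,Y)$ for $i\geq 1$.
\end{remark}

\section{A translation principle for uniform right ideals}
\label{sec.translation}

Every uniform right ideal $U$ of a simple noetherian ring $R$ gives a Morita context between $R$ and the domain $\End_R(U)$. Its trace ideal in $R$ is all of $R$. By the dual basis lemma, its other trace ideal is all of $\End_R(U)$ precisely when $U$ is projective. This is the situation met in \cite[\S 3]{FGW}, where such a context gives an equivalence only after passing to a quotient category. We now show how to move $U$ until the context becomes a Morita equivalence.

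\begin{proposition}\label{prop.drop}
Assume Hypothesis~\ref{hyp}. Let $K$ be a finitely generated torsion-free module of projective dimension $e$, where $1\leq e<\infty$. Then $K$ has an essential submodule $K'$ with $\pd K'<e$.
\end{proposition}

\begin{proof}
Put $n=\rk R$ and $r=\rk K$. The $Q$-modules $K^n\otimes_RQ$ and $Q^r$ have the same length, so they are isomorphic. Multiplying the members of a basis by regular elements of $R$, we find a basis of $K^n\otimes_RQ$ inside $K^n$. This gives an exact sequence
\[
0\to R^r\to K^n\xrightarrow{\pi}M\to0
\]
in which $M$ is torsion. Since $e\geq1$, we have $\pd M\leq e$.

Let $f\colon K\to M$ be the restriction of $\pi$ to the first summand, and let $Y$ be any $R$-module. The map $\Ext^e_R(M,Y)\to\Ext^e_R(K^n,Y)$ is onto, because $\Ext^e_R(R^r,Y)=0$. Restriction to a direct summand is also onto. Hence $f$ induces a surjection
\[
f^*\colon\Ext^e_R(M,Y)\to\Ext^e_R(K,Y).
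\]

By (F3) there is a nonzero homomorphism $\lambda\colon K\to R$. By Theorem~\ref{thm.surj} there is $b\in M$ such that $g=f+b\lambda$ is surjective. Since $b\lambda$ factors through $R$, it induces zero on $\Ext^e_R(-,Y)$. So $g^*=f^*$ is surjective for every $Y$.

Let $K'=\ker g$, which is essential in $K$ by (F2). The sequence $0\to K'\to K\to M\to0$ gives the exact sequence
\[
\Ext^e_R(M,Y)\xrightarrow{g^*}\Ext^e_R(K,Y)\to\Ext^e_R(K',Y)\to\Ext^{e+1}_R(M,Y)=0 .
\]
Therefore $\Ext^e_R(K',Y)=0$ for every $Y$, and $\pd K'<e$.
\end{proof}

Repeated use of the proposition gives the following.

\begin{corollary}\label{cor.essential}
Assume Hypothesis~\ref{hyp}. Every finitely generated torsion-free module of finite projective dimension has an essential projective submodule. \qed
\end{corollary}

We can now prove the main result.

\begin{theorem}\label{thm.main}
Let $R$ be a simple noetherian $\kk$-algebra of finite global dimension. Then every nonzero right ideal of $R$ contains a uniform projective right ideal $U$, and $R$ is Morita equivalent to the simple noetherian domain $\End_R(U)$.
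\end{theorem}

\begin{proof}
Hypothesis~\ref{hyp} holds with $d=\gldim R$. A nonzero right ideal contains a uniform right ideal, which has finite projective dimension. By Corollary~\ref{cor.essential}, the latter has an essential projective submodule $U$. This module is again uniform, so Lemma~\ref{lem.criterion} applies. Being simple and being noetherian are Morita invariant properties.
\end{proof}

In the next statement we drop the convention that rings are $\kk$-algebras.

\begin{corollary}\label{cor.finite}
Let $R$ be any simple noetherian ring of finite global dimension, with center $F$. If $F$ is infinite, then $R$ is Morita equivalent to a domain. In all cases, $R\otimes_FF(s)$ is Morita equivalent to a domain, where $s$ is an indeterminate.
\end{corollary}

\begin{proof}
For the first claim take $\kk=F$. The ring $R\otimes_FF(s)$ is simple because $R$ is central simple over $F$. It is a central localization of $R[s]$, so it is noetherian of global dimension at most $\gldim R+1$. Now take $\kk=F(s)$.
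\end{proof}

\begin{remark}
The infinitude of $\kk$ enters only in the proof of Proposition~\ref{prop.grade}, where finitely many values of each variable must be avoided. We have no bound on the number of these values, and we do not know whether Theorem~\ref{thm.main} holds over a finite field. Finite global dimension cannot be omitted, since the ring of \cite{ZN,StEx} is an algebra over an infinite field.
\end{remark}

\section{Projective modules over simple noetherian algebras}
\label{sec.proj}

For the rest of the paper we assume Hypothesis~\ref{hyp}, and all projective modules are finitely generated. We deduce splitting and cancellation theorems from Theorem~\ref{thm.surj}, and use them to decide when $R$ is a matrix ring over a domain.

\subsection{Splitting}

Both theorems rest on the following lemma.

\begin{lemma}\label{lem.perturb}
Let $P$ and $X$ be projective modules with $\rk P>\rk X$. Let $\alpha\colon P\to X$ be a homomorphism and $X'$ a submodule of $X$ with $\alpha(P)+X'=X$. Then there is a surjection $\psi\colon P\to X$ with $(\psi-\alpha)(P)\subseteq X'$.
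\end{lemma}

\begin{proof}
Let $\Lambda$ be the set of homomorphisms $\varphi\colon P\to X$ with $(\varphi-\alpha)(P)\subseteq X'$. Every $\varphi\in\Lambda$ satisfies $\varphi(P)+X'=X$. Choose $\varphi\in\Lambda$ with $\rk\varphi(P)$ as large as possible, and choose a submodule $L\subseteq P$ maximal subject to $L\cap\ker\varphi=0$. Then $L\oplus\ker\varphi$ is essential in $P$, so
\[
\rk L=\rk\varphi(L)=\rk\varphi(P)\leq\rk X<\rk P .
\]
By (F3), applied to $P/L$, there is a nonzero homomorphism $\lambda\colon P\to R$ with $\lambda(L)=0$. By (F2), the right ideal $J=\lambda(\ker\varphi)$ is nonzero.

We claim that $X/\varphi(L)$ is torsion. Let $C$ be the quotient of this module by its torsion submodule. Since $\varphi(P)/\varphi(L)$ is torsion, $X'$ maps onto $C$. If $C\neq0$, then by (F4) there is $x\in X'$ such that $xJ$ has nonzero image in $C$. The map $\varphi+x\lambda$ belongs to $\Lambda$, and its image contains both $\varphi(L)$ and $xJ$. That image has rank greater than $\rk\varphi(P)$, contradicting the choice of $\varphi$. This proves the claim.

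Now put
\[
M=(X'+\varphi(L))/\varphi(L)\quad\text{and}\quad K=\varphi^{-1}(X'+\varphi(L)),
\]
and let $f\colon K\to M$ be induced by $\varphi$. By the claim, $M$ and $P/K$ are torsion. In particular $\lambda$ is nonzero on $K$. Theorem~\ref{thm.surj} gives $b\in M$ such that $f+b\lambda|_K$ is surjective. Lift $b$ to an element $x\in X'$ and set $\psi=\varphi+x\lambda\in\Lambda$. Then $\psi(L)=\varphi(L)$, and $\psi(K)$ maps onto $M$. Hence $\psi(P)\supseteq X'$. Since $\psi(P)+X'=X$, the map $\psi$ is surjective.
\end{proof}

\begin{theorem}\label{thm.split}
If $P$ and $X$ are projective modules with $\rk X<\rk P$, then $X$ is isomorphic to a direct summand of $P$. Consequently, every element of $K_0(R)$ of positive rank is the class of a projective module.
\end{theorem}

\begin{proof}
Take $\alpha=0$ and $X'=X$ in Lemma~\ref{lem.perturb}. The resulting surjection splits, so $P\cong X\oplus P'$ and $[P]-[X]=[P']$.
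\end{proof}

\begin{corollary}\label{cor.uniform}
The following conditions are equivalent, and they all hold if $\gldim R<\infty$.
\begin{enumerate}
\item The ring $R$ is Morita equivalent to a domain.
\item Some uniform right ideal of $R$ has finite projective dimension.
\item The homomorphism $\rk\colon K_0(R)\to\ZZ$ is surjective.
\item Every projective module is a direct sum of uniform modules.
\end{enumerate}
When they hold, $R$ is either a domain or has an idempotent other than $0$ and $1$.
\end{corollary}

\begin{proof}
Condition (2) is clear when $\gldim R<\infty$, and it implies (1) by Corollary~\ref{cor.essential} and Lemma~\ref{lem.criterion}. The same lemma shows that (1) implies (3). If (3) holds, then Theorem~\ref{thm.split} gives a projective module $U$ of rank one. It also shows that $U$ is a summand of every projective module of rank at least two, so (4) follows by induction on the rank. Applying (4) to $R_R$ gives (2).

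Finally, if (4) holds and $R$ has no nontrivial idempotent, then $R_R$ is uniform. In that case $R\cong\End_R(R_R)$ is a domain.
\end{proof}

\subsection{Cancellation and matrix rings}

The passage from Lemma~\ref{lem.perturb} to cancellation follows the classical argument of Bass \cite{BassK}.

\begin{theorem}\label{thm.cancel}
Suppose that $R$ satisfies the conditions of Corollary~\ref{cor.uniform}. Let $P$ and $P'$ be projective modules with $[P]=[P']$ in $K_0(R)$. If $\rk P\geq2$, then $P\cong P'$.
\end{theorem}

\begin{proof}
We have $P\oplus X\cong P'\oplus X$ for some projective module $X$. Write $X$ as a direct sum of uniform modules. Cancelling these one at a time, we reduce to the case $\rk X=1$. There is then a surjection $(\alpha,\beta)\colon P\oplus X\to X$ whose kernel is isomorphic to $P'$.

Apply Lemma~\ref{lem.perturb} with $X'=\beta(X)$ to obtain a surjection $\psi\colon P\to X$. Since $P$ is projective, $\psi=\alpha+\beta\gamma$ for some $\gamma\colon P\to X$. Since $X$ is projective, $\psi\delta=\mathrm{id}_X-\beta$ for some $\delta\colon X\to P$. Precomposing $(\alpha,\beta)$ with the automorphism $(p,x)\mapsto(p,x+\gamma(p))$ gives $(\psi,\beta)$. Precomposing this with $(p,x)\mapsto(p+\delta(x),x)$ gives $(\psi,\mathrm{id}_X)$. The kernel of the last map is isomorphic to $P$.
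\end{proof}

\begin{corollary}\label{cor.matrix}
Let $n=\rk R$. Then $R$ is isomorphic to a matrix ring over a domain if and only if $[R]\in nK_0(R)$.
\end{corollary}

\begin{proof}
Suppose that $R\cong M_l(D)$ for a domain $D$. Then $D$ is noetherian, so $R_R$ is a direct sum of $l$ isomorphic uniform modules. Thus $l=n$ and $[R]\in nK_0(R)$.

Conversely, suppose that $[R]=n\xi$. If $n=1$ then $R$ is a domain, so assume that $n\geq2$. The class $\xi$ has rank one. Hence the conditions of Corollary~\ref{cor.uniform} hold, and $\xi=[U]$ for a uniform projective module $U$ by Theorem~\ref{thm.split}. Theorem~\ref{thm.cancel} gives $R_R\cong U^n$. Therefore $R\cong M_n(\End_R(U))$, and $\End_R(U)$ is a domain.
\end{proof}

We close with a ring for which none of the obvious projective modules is uniform.

\begin{example}\label{ex.alt}
Let $G$ be the alternating group on seven letters. Its six-dimensional irreducible representation gives an action on the sixth complex Weyl algebra $A$. Let $\omega$ be the $\CC^\times$-valued $2$-cocycle coming from the double cover of $G$, and let $R=A*_\omega G$ be the crossed product. The action is outer, so $R$ is simple. It is noetherian, and its global and Krull dimensions are both $6$, so the earlier theorems quoted in the introduction do not apply.

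By Quillen's theorem on filtered rings \cite[\S 6]{Quillen}, the group $K_0(R)$ has as a basis the classes of the modules $P_V=V\otimes_{\CC_\omega G}R$, where $V$ runs over the simple modules of the twisted group algebra $\CC_\omega G$. These have dimensions $4,4,14,14,20,20,36$ \cite{Atlas}. The module $P_V$ is free of rank $\dim V$ over $A$, so $\rk P_V$ is proportional to $\dim V$. As $\rk\colon K_0(R)\to\ZZ$ is onto, the ranks of the $P_V$ are
\[
2,\ 2,\ 7,\ 7,\ 10,\ 10,\ 18 .
\]
So no $P_V$ is uniform. However, if $\dim V=14$ and $\dim V'=4$, then Theorem~\ref{thm.split} gives $P_V\cong P_{V'}^{\,3}\oplus U$ with $U$ uniform, and $R$ is Morita equivalent to the domain $\End_R(U)$. On the other hand, $\rk R=1260$ does not divide $[R]=\sum_V(\dim V)[P_V]$. Thus $R$ is not a matrix ring over a domain.
\end{example}

\end{document}
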